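\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sp}{\mathbb S}
\newcommand{\W}{\mathcal W}
\newcommand{\e}{\epsilon}
\newcommand{\n}{\nabla}
\newcommand{\II}{I\!I}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Improved log-Sobolev inequality]{An improved logarithmic Sobolev inequality on self-shrinkers and submanifolds}
\author{Claude}
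\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 53C40; Secondary: 53E10, 53A10, 35A23}
\keywords{Log-Sobolev inequality, ABP method, self-shrinker, entropy}

\begin{abstract}
We show that the mean curvature term in the logarithmic Sobolev inequality for $n$-dimensional submanifolds of Euclidean space is never optimal. In every codimension, $|H|^2$ can be replaced by $(1-\e_n)|H|^2$ with $\e_n=(\sqrt n+13)^{-2}\log 2$, and this is asymptotically best possible as $n\to\infty$. We also prove a dimension-free remainder estimate in terms of the second fundamental form. Both results strengthen the inequality of Wang, Xia and Zhang on self-shrinkers. As an application, every non-flat properly immersed self-shrinker has entropy larger than $1.03$, whatever its dimension and codimension.
\end{abstract}

\maketitle

\section{Introduction}

Sharpening a result of Ecker \cite{Ecker}, Brendle \cite{Brendle22} proved by the Alexandrov--Bakelman--Pucci (ABP) method that closed submanifolds of Euclidean space satisfy a logarithmic Sobolev inequality (LSI) with the constant of $\R^n$. Balogh and Krist\'aly \cite{BK} extended it to complete submanifolds and showed that equality holds only for Gaussians on planes.

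To state these results, let $x:\Sigma^n\to\R^{n+m}$ be a smooth immersion of a manifold without boundary, with second fundamental form $\II$ and mean curvature vector $H=\tr\II$. We call $f\ge0$ \emph{admissible} if $\int_\Sigma f=1$, $\sqrt f\in W^{1,2}(\Sigma)$, the functions $|H|^2f$ and $f\log f$ are integrable, and either $\Sigma$ is complete or $f$ has compact support.

\medskip
\noindent{\bf Theorem A} (\cite{Brendle22,BK}). \textit{If $\Sigma$ is complete and $f$ is admissible, then
\[
\delta(f):=\int_\Sigma\Big\{\frac{|\n f|^2}{f}-f\log f+|H|^2f\Big\}dvol-n-\frac n2\log(4\pi)\ \ge\ 0 .
\]}

The submanifold $\Sigma$ is a \emph{self-shrinker} if $H+\frac12x^\perp=0$. Put $d\gamma=(4\pi)^{-n/2}e^{-|x|^2/4}dvol$. The following theorem of Wang, Xia and Zhang is the non-compact counterpart of a result in \cite{Brendle22}.

\medskip
\noindent{\bf Theorem B} (\cite{WXZ}). \textit{On a complete, non-compact, properly embedded self-shrinker, every positive function $\varphi$ with $\int_\Sigma\varphi\,d\gamma=1$ satisfies
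\[
\int_\Sigma\frac{|\n\varphi|^2}{\varphi}\,d\gamma\ge\int_\Sigma\varphi\log\varphi\,d\gamma .
\]}

Both theorems are sharp on planes, but planes say nothing about the curvature term. In this paper we show that it can be improved. Throughout,
\[
\e_n:=\frac{\log 2}{(\sqrt n+13)^2}.
\]

\begin{theorem}\label{thm1}
Let $\Sigma^n\subset\R^{n+m}$ be a properly immersed self-shrinker. If $\varphi\ge0$, $\sqrt\varphi\in W^{1,2}(d\gamma)$ and $\int_\Sigma\varphi\,d\gamma=1$, then
\begin{align}
\int_\Sigma\frac{|\n\varphi|^2}{\varphi}\,d\gamma&\ge\int_\Sigma\varphi\log\varphi\,d\gamma+\frac{\e_n}{4}\int_\Sigma|x^\perp|^2\varphi\,d\gamma,\label{sh1}\\
\int_\Sigma\frac{|\n\varphi|^2}{\varphi}\,d\gamma&\ge\int_\Sigma\varphi\log\varphi\,d\gamma+\frac12\int_\Sigma\log\Big(1+\frac\pi4|\II|^2\Big)\varphi\,d\gamma.\label{sh2}
\end{align}
\end{theorem}

This follows from two inequalities for arbitrary submanifolds. The first is our main result. Let $\Lambda_n=|\Sp^n|\,(n/2\pi e)^{n/2}$ be the entropy of the round $n$-sphere. By Stirling's formula, $\Lambda_n=\sqrt2+O(1/n)$.

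\begin{theorem}\label{thm2}
For every immersion $\Sigma^n\to\R^{n+m}$ and every admissible $f$,
\begin{equation}\label{main}
\int_\Sigma\Big\{\frac{|\n f|^2}{f}-f\log f+(1-\e_n)|H|^2f\Big\}dvol\ge n+\frac n2\log(4\pi).
\end{equation}
The largest number $\e_n^*$ that can replace $\e_n$ for all $m$, $\Sigma$ and $f$ satisfies $\e_n\le\e_n^*\le1-\Lambda_n^{-2/n}$. In particular,
\[
\e_n^*=\frac{\log2}{n}\big(1+O(n^{-1/2})\big).
\]
\end{theorem}

The second inequality improves Theorem A even on minimal submanifolds.

\begin{theorem}\label{thm3}
For every immersion $\Sigma^n\to\R^{n+m}$ and every admissible $f$,
\begin{equation}\label{rem}
\delta(f)\ge\frac12\int_\Sigma f\log\Big(1+\max\Big\{\frac{2|H|^2}{n+1},\ \frac\pi4|\II|^2\Big\}\Big)dvol .
\end{equation}
The factor $\frac12$ cannot be increased in any dimension $n\ge2$.
\end{theorem}

The entropy of a properly immersed self-shrinker is $\lambda(\Sigma)=\int_\Sigma d\gamma$; see \cite{CoMi}. For constant $\varphi$, Theorem B says that $\lambda(\Sigma)\ge1$. White's regularity theorem \cite{White} gives a gap above $1$, with a constant obtained by compactness in each dimension. Since the $\II$-term in \eqref{rem} is dimension-free, we obtain a universal gap.

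\begin{theorem}\label{thm4}
\emph{(i)} A properly immersed self-shrinker $\Sigma^n\subset\R^{n+m}$ which is not a multiplicity one plane has $\lambda(\Sigma)>1.03$.

\emph{(ii)} If $n\ge6$, a closed minimally immersed $L^n\subset\Sp^{n+m}$ which is not totally geodesic has $|L|>1.004\,|\Sp^n|$.
\end{theorem}

We do not determine $\e_n^*$ exactly, and we do not claim that the numbers $\frac\pi4$, $1.03$ and $1.004$ are optimal. We expect that the answer to the following question is affirmative.

\medskip
\noindent{\bf Question 1.} \textit{Is $\e_n^*=1-\Lambda_n^{-2/n}$, so that both Gaussians on planes and constants on round spheres are extremal?}
\medskip

We comment on related work. Case and Mengesha \cite{CaMe} proved the sharp $L^2$ Michael--Simon inequality in every codimension. For $n\ge3$ it implies an entropy inequality which is sharp on spheres, but which has the extra factor $\frac n{n-2}$ in front of $|\n f|^2/f$ and is not sharp on planes. Chen and Ma \cite{ChMa} extended Theorem A to Cartan--Hadamard ambient manifolds, keeping the coefficient $1$ of $|H|^2$. Xu and Zhu \cite{XuZhu} obtained the sharp $L^p$-Sobolev inequality, $2\le p<n$, on minimal submanifolds, and Pham \cite{Pham} proved an LSI for closed submanifolds with $|H|$ constant. To our knowledge, no coefficient smaller than $1$ was known in Theorem A.

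As for Theorem \ref{thm4}, sharp bounds are known in codimension one for closed self-shrinkers \cite{CIMW} and for minimal hypersurfaces of spheres \cite{OAI}. In arbitrary codimension, the volume gaps of Cheng--Li--Yau \cite{CLY} and Ge--Li \cite{GeLi} depend on $n$. Combining (ii) with \cite{CLY} for $n\le5$ gives one gap for all dimensions.

Let us describe the proofs. For Theorem \ref{thm3} we follow Brendle's ABP argument, with the logarithm of a minimizer as the potential, and we estimate the Jacobian only after integrating over the normal space. In $\R^n$, keeping the loss in the Jacobian estimate is a known source of remainder terms; see \cite{FIL}.

The remainder in \eqref{rem} is comparable to $|H|^2/n$ only where $|H|^2\lesssim n$, so it does not imply \eqref{main}. The missing ingredient is the following.

\medskip
\noindent{\bf Observation.} \textit{If the LSI fails with the coefficient $1-\e$, then a suitably rescaled minimizer satisfies $|H|\le\sqrt n$ up to an error of relative size $15\sqrt\e$ in $L^2$.}
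\medskip

To prove it we use the Poincar\'e inequality of the minimizer, as in \cite{CaMe,ChMa}. We combine it with an exact formula for the loss of deficit when a random point of $\Sigma$ is observed through Gaussian noise. This is a submanifold version of a formula of Eldan, Lehec and Shenfeld \cite{ELS}. It shows that the deficit controls the oscillation of the tangent planes, with a dimension-free constant.

Section \ref{sec2} proves Theorem \ref{thm3}, Section \ref{sec3} proves Theorem \ref{thm2}, and Section \ref{sec4} proves Theorems \ref{thm1} and \ref{thm4}.

\section{LSI with a curvature remainder}\label{sec2}

Norms of matrices and tensors are Hilbert--Schmidt norms. For $\tau>0$ put
\[
\delta_\tau(f)=\int_\Sigma\Big\{\tau\frac{|\n f|^2}{f}+\tau|H|^2f-f\log f\Big\}-n-\frac n2\log(4\pi\tau).
\]
This quantity is unchanged when $(x,f,\tau)$ is replaced by $(cx,c^{-n}f,c^2\tau)$. Hence \eqref{rem} for all $\Sigma$ is equivalent to
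\begin{equation}\label{remtau}
\delta_\tau(f)\ge\frac12\int_\Sigma f\log\Big(1+\tau\max\Big\{\frac{2|H|^2}{n+1},\ \frac\pi4|\II|^2\Big\}\Big)
\end{equation}
for one, and then every, value of $\tau$. We work with $\tau=\frac12$.

It suffices to prove \eqref{main} and \eqref{rem} for $f$ with compact support. Indeed, if $\Sigma$ is complete, take compactly supported cut-off functions $0\le\chi_k\le1$ with $\chi_k\to1$ and $\sup|\n\chi_k|\to0$. For $f_k=\chi_k^2f/\int\chi_k^2f$, all the integrals involved converge by dominated convergence, except the remainder in \eqref{rem}, to which Fatou's lemma applies.

We begin with two estimates for Gaussian integrals. Let $g$ be a standard real Gaussian variable and $\nu$ the standard Gaussian measure on $\R^m$.

\begin{lemma}\label{lem:umb}
For all $t\in\R$ and $h\ge0$,
\[
\E\Big(\frac{t+hg}{n}\Big)_+^n\le e^{t-n+h^2/2}\Big(1+\frac{h^2}{n+1}\Big)^{-1/2}.
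\]
\end{lemma}

\begin{proof}
The function $M(z)=\E(z+g)_+^n$ is smooth and positive, and it is log-concave as a convolution of log-concave functions. Gaussian integration by parts gives $M''+zM'=nM$. So $r=M'/M>0$ satisfies
\[
u:=-r'=r^2+zr-n\ge0 ,
\]
and in particular $r>-z$. We claim that
\begin{equation}\label{barrier}
u\ge b(r):=\frac{r^2}{n+1+r^2}.
\end{equation}
Put $\zeta(r)=\frac nr-r+\frac r{n+1+r^2}$ and $\eta(z)=z-\zeta(r(z))$. Then $\zeta'<0$ and $r\eta=u-b(r)$. Wherever $\eta<0$ we have $u<b(r)$, and therefore
\[
\eta'=1+\zeta'(r)u\ge1+\zeta'(r)b(r)=\frac{(n+1)(n+1+3r^2)}{(n+1+r^2)^3}>0 .
\]
Thus $\eta(z_0)<0$ would imply $\eta\le\eta(z_0)$ on $(-\infty,z_0]$. This is impossible, because $\eta\ge-1/r$ and $r\to\infty$ as $z\to-\infty$. This proves \eqref{barrier}.

By \eqref{barrier} and the polynomial growth of $M$, the function $r$ is a decreasing diffeomorphism from $\R$ onto $(0,\infty)$. For $h>0$, substituting $t=hz$, let
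\begin{align*}
q(h)&:=\sup_t\Big\{\log\E\Big(\frac{t+hg}{n}\Big)_+^n-t\Big\}+n-\frac{h^2}2\\
&=\sup_z\{\log M(z)-hz\}+n\log\frac hn+n-\frac{h^2}2 .
\end{align*}
The supremum is attained where $r(z)=h$. Hence
\[
hq'(h)=n-hz-h^2=-u\le-b(h),
\]
so $q(h)+\frac12\log(1+\frac{h^2}{n+1})$ is non-increasing. The inequality $s_+\le e^{s-1}$ settles the case $h=0$ and gives $q\le0$. Letting $h\to0$ in the monotone quantity finishes the proof.
\end{proof}

For a symmetric matrix $X$, let $\det_+X=\det X$ if $X\ge0$, and $\det_+X=0$ otherwise.

\begin{lemma}\label{lem:fibre}
Let $B$ be a linear map from $\R^m$ to the symmetric $n\times n$ matrices, and define $H\in\R^m$ by $\tr B(y)=\la H,y\ra$. For every symmetric matrix $S$,
\[
\int_{\R^m}{\det}_+(S-B(y))\,d\nu(y)\le e^{\tr S-n+|H|^2/2}\Big(1+\max\Big\{\frac{|H|^2}{n+1},\ \frac\pi8|B|^2\Big\}\Big)^{-1/2}.
\]
\end{lemma}

\begin{proof}
The bound with $|H|^2/(n+1)$ follows from the arithmetic-geometric mean inequality and Lemma \ref{lem:umb}.

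For the other bound let $k(r)=(1+r)e^{-r}$. The function $t\mapsto\log k(\sqrt t)$ has derivative $-1/(2+2\sqrt t)$. So it is convex and, as it vanishes at $0$, superadditive. Moreover $se^{1-s}\le k(|s-1|)$ for $s\ge0$. Applying these facts to the eigenvalues of $X$ gives
\[
{\det}_+X\le e^{\tr X-n}\,k(|X-I|).
\]
After the change of variables $y\mapsto y-H$, the integral in the lemma is therefore at most
\[
e^{\tr S-n+|H|^2/2}\int k\big(|S+B(H)-I-B(y)|\big)\,d\nu(y).
\]
By Anderson's inequality \cite{Anderson}, a centered Gaussian measure gives a symmetric convex set at least as much mass as any of its translates. Since $k$ is decreasing, the last integral is at most $\int k(|B(y)|)\,d\nu$.

In a suitable orthonormal basis, $|B(y)|^2=\sum a_\alpha^2y_\alpha^2$ with $\sum a_\alpha^2=|B|^2$. The function $k(\sqrt t)$ is convex, so Jensen's inequality gives
\[
\int k(|B(y)|)\,d\nu\le\E\,k(|B||g|).
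\]
Finally we compare $k$ with $k_0(r)=e^{-\pi r^2/16}$. Both have integral $2$ over $(0,\infty)$. Since $r^{-2}\log k(r)$ increases from $-\frac12$ to $0$, the difference $k-k_0$ changes sign once, from negative to positive. Hence its integral against any decreasing function is non-positive, and
\[
\E\,k(|B||g|)\le\E\,k_0(|B||g|)=\Big(1+\frac\pi8|B|^2\Big)^{-1/2}.\qedhere
\]
\end{proof}

Let $\Omega\subset\Sigma$ be a relatively compact open set with smooth, possibly empty, boundary. Given a Lipschitz function $V$ on $\overline\Omega$, define
\[
\W_V(w)=\int_\Omega\big(2|\n w|^2+Vw^2-w^2\log w^2\big)-n-\frac n2\log(2\pi)
\]
for $w\in W^{1,2}_0(\Omega)$ with $\int w^2=1$. Note that $\W_{|H|^2/2}(w)=\delta_{1/2}(w^2)$.

The following facts are standard; see \cite{Rothaus}. By the Sobolev and Rellich theorems, $\W_V$ attains its infimum $\mu$ at some $w\ge0$. Any such minimizer is a weak solution of
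\begin{equation}\label{EL}
-2\Delta w+Vw-w\log w^2=\Big(\mu+n+\frac n2\log(2\pi)\Big)w .
\end{equation}
This equation is subcritical. So $w\in C^1(\overline\Omega)$, $w=0$ on $\partial\Omega$, and $w$ is $C^2$ on $\Omega_+=\{w>0\}$.

\medskip
\noindent{\it Proof of Theorem \ref{thm3}.} Take
\[
V=\frac12|H|^2-\frac12\log\Big(1+\max\Big\{\frac{|H|^2}{n+1},\ \frac\pi8|\II|^2\Big\}\Big).
\]
We have to show that $\mu\ge0$ for every $\Omega$. Let $w\ge0$ be a minimizer, and write $w^2=(2\pi)^{-n/2}e^{-\ell}$ on $\Omega_+$. Then \eqref{EL} becomes
\begin{equation}\label{EL2}
\Delta\ell-\tfrac12|\n\ell|^2+V+\ell-n=\mu .
\end{equation}
Since $\ell\to\infty$ at $\partial\Omega_+$, for each $\xi\in\R^{n+m}$ the function $\ell-\la\xi,x\ra$ attains its minimum at some $p\in\Omega_+$. At this point $\xi=\n\ell(p)+y$ with $y\in T_p^\perp\Sigma$, and $\n^2\ell-\la\II,y\ra\ge0$.

As in \cite{Brendle22}, the map $(p,y)\mapsto\n\ell(p)+y$ has Jacobian determinant $\det(\n^2\ell-\la\II,y\ra)$. The area formula, Lemma \ref{lem:fibre} and \eqref{EL2} give
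\begin{align*}
1&\le(2\pi)^{-n/2}\int_{\Omega_+}e^{-|\n\ell|^2/2}\int_{T_p^\perp\Sigma}{\det}_+\big(\n^2\ell-\la\II,y\ra\big)\,d\nu(y)\,dvol(p)\\
&\le(2\pi)^{-n/2}\int_{\Omega_+}e^{-|\n\ell|^2/2+\Delta\ell-n+V}=e^\mu\int_\Omega w^2=e^\mu .
\end{align*}
This proves \eqref{rem}.

For the optimality, let $\Sigma_0\subset\R^3$ be Schwarz's triply periodic minimal surface, and let $\Sigma_t=t\Sigma_0\times\R^{n-2}$. As $t\to0$, the measures $t\,dvol_{\Sigma_t}$ converge weakly to a positive multiple of Lebesgue measure on $\R^{n+1}$. Fix a nonzero $\phi\in C_c^\infty(\R^{n+1})$ and put $f_t=\phi^2/\int_{\Sigma_t}\phi^2$. Then $\delta(f_t)=\log(1/t)+O(1)$. On the other hand, $\II\ne0$ almost everywhere on $\Sigma_0$, and $|\II|$ scales like $1/t$. By periodicity,
\[
\int_{\Sigma_t}f_t\log\Big(1+\frac\pi4|\II|^2\Big)\ge(2-o(1))\log(1/t).
\]
So the factor $\frac12$ cannot be increased. \qed

\section{LSI with a smaller mean curvature term}\label{sec3}

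In this section $f=w^2$, where $w\ge0$ is Lipschitz with compact support and $\int f=1$. We write $\E$, $\Var$, $\Ent$ and $\|\cdot\|$ for the expectation, variance, entropy and $L^2$ norm with respect to $f\,dvol$. For a vector- or matrix-valued function, $\Var$ is the sum of the variances of the components.

Let $P$ be the orthogonal projection onto $T\Sigma$, let $P^\perp=I-P$, and put
\[
v=\n\log f+H\quad\text{on }\{f>0\}.
\]
Then $\E|v|^2=\int(4|\n w|^2+|H|^2w^2)$. For every locally Lipschitz $\xi:\Sigma\to\R^{n+m}$, the divergence theorem gives
\begin{equation}\label{div}
\E\big[\dv_\Sigma\xi+\la v,\xi\ra\big]=0 .
\end{equation}
In particular $\E v=0$ and $\E\la v,x\ra=-n$.

We first show that the deficit controls the tangent planes.

\begin{proposition}\label{prop:tilt}
Suppose that $\Var\phi\le\E|\n\phi|^2$ for all smooth functions $\phi$ on $\Sigma$. Then
\[
\Var P\le\frac{2}{1-\log2}\,\delta_{1/2}(f).
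\]
\end{proposition}

\begin{proof}
Let $p\in\Sigma$ be a random point with density $f$, and let $G$ be an independent standard Gaussian vector in $\R^{n+m}$. In this proof $\E$ also averages over $G$. For $s>0$ put $Z=\sqrt s\,x(p)+G$.

\medskip
\noindent{\bf Step 1.} A formula for the deficit.

The conditional density $f_s$ of $p$ given $Z$ is proportional to $f\exp(\sqrt s\la Z,x\ra-\frac s2|x|^2)$. Its associated vector is
\[
v_s=\n\log f_s+H=v+\sqrt s\,PG,\qquad\text{and}\qquad\E|v_s|^2=\E|v|^2+sn .
\]
Applying \eqref{div} to $f_s$ gives $\E[v_s\mid Z]=0$ and $\E[\la v_s,x\ra\mid Z]=-n$. Set
\[
\hat x=\E[x\mid Z],\qquad\mathcal M(s)=\E|x-\hat x|^2,\qquad R_s=x-\hat x+\frac{v_s}{1+s}.
\]
Expanding the square, we get
\begin{equation}\label{Rs}
\E|R_s|^2=\mathcal M(s)-\frac n{1+s}+\frac{\E|v|^2-n}{(1+s)^2}.
\end{equation}
The quantity $\E\int f_s\log f_s-\int f\log f$ is the mutual information of $x$ and $Z$. It vanishes at $s=0$, and by the theorem of Guo, Shamai and Verd\'u \cite{GSV} its derivative in $s$ is $\frac12\mathcal M(s)$. For $S>0$ and $\tau=\frac1{2(1+S)}$ we therefore have
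\begin{align*}
\delta_{1/2}(f)-\E\,\delta_\tau(f_S)&=\frac{S(\E|v|^2-n)}{2(1+S)}+\frac12\int_0^S\mathcal M(s)\,ds-\frac n2\log(1+S)\\
&=\frac12\int_0^S\E|R_s|^2\,ds ,
\end{align*}
where the last step is \eqref{Rs}. Since $\delta_\tau(f_S)\ge0$ by \eqref{remtau}, it follows that
\begin{equation}\label{deficit}
\delta_{1/2}(f)\ge\frac12\int_0^\infty\E|R_s|^2\,ds .
\end{equation}

\noindent{\bf Step 2.} A lower bound for $R_s$.

Using $\sqrt s\,PG=\sqrt sZ-sx-\sqrt s\,P^\perp G$, we write
\[
(1+s)R_s=x+v-\sqrt s\,P^\perp G-\psi(Z),\qquad\psi(Z)=(1+s)\hat x-\sqrt sZ .
\]
The map $\psi$ is smooth and its derivatives are bounded, because $x$ is bounded on the support of $f$. For $a\in\R^{n+m}$ define the matrix
\[
K(a)=-s^{-1/2}\,\E_G\,D\psi(\sqrt s\,a+G).
\]
Fix $p$ and regard $F=(1+s)R_s$ as a function of $G$. Then $\E_GDF=-\sqrt s\,(P^\perp-K(x))$ and $\E_GD^2F=DK(x)$. Bessel's inequality for the Hermite polynomials of degrees one and two gives
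\[
\E_G|F|^2\ge|\E_GDF|^2+\tfrac12|\E_GD^2F|^2=s|P^\perp-K(x)|^2+\tfrac12|DK(x)|^2 .
\]
We average over $p$ and apply the Poincar\'e inequality to the entries of $K(x)$. Since $\sqrt{\Var P}\le\|P^\perp-K\|+\sqrt{\Var K}$, the Cauchy--Schwarz inequality yields
\[
(1+s)^2\,\E|R_s|^2\ge s\|P^\perp-K\|^2+\tfrac12\Var K\ge\frac s{1+2s}\Var P .
\]
The proposition follows from \eqref{deficit} and
\[
\int_0^\infty\frac{s\,ds}{(1+s)^2(1+2s)}=1-\log2 .\qedhere
\]
\end{proof}

Next we replace a counterexample to \eqref{main} by an extremal one.

\begin{lemma}\label{lem:min}
Let $0<\e<1$, and suppose that $\delta(f_0)<\e\int|H|^2f_0$ for some admissible $f_0$. Then, after a dilation and a translation of $\Sigma$, there is $f=w^2$ as above such that $\E x=0$ and, with $\beta:=\e\,\E|H|^2$,
\begin{gather}
0\le2\,\delta_{1/2}(f)<\beta,\qquad\E|v|^2=n+\beta,\label{min1}\\
\Ent(\phi^2)\le2\,\E|\n\phi|^2\quad\text{for all locally Lipschitz }\phi.\label{min2}
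\end{gather}
\end{lemma}

\begin{proof}
We may assume that $f_0$ has compact support in a set $\Omega$ as in Section \ref{sec2}. For $w\in W_0^{1,2}(\Omega)$ with $\int w^2=1$, put $Q_\e(w)=\int(4|\n w|^2+(1-\e)|H|^2w^2)$ and
\[
\mathcal G_\e(w)=\min_{\tau>0}\Big\{\delta_\tau(w^2)-\e\tau\int|H|^2w^2\Big\}=\frac n2\log\frac{Q_\e(w)}{2\pi en}-\int w^2\log w^2 .
\]
The minimum is attained at $\tau=n/(2Q_\e(w))$, and $\mathcal G_\e$ is invariant under dilations. By assumption, $\inf\mathcal G_\e<0$.

By \eqref{remtau} we have $\mathcal G_0\ge0$. Together with $\int w^2\log w^2\ge-\log|\Omega|$, this bounds $Q_0$ below by a positive constant. It also gives
\[
\mathcal G_\e\ge\frac n2\log\frac{Q_\e}{Q_0}\ge\frac n2\log\max\Big\{1-\e,\ 1-\frac{\sup_\Omega|H|^2}{Q_0}\Big\}.
\]
So the infimum is finite and, as it is negative, $Q_0$ is bounded along minimizing sequences. By Rellich's theorem there is a minimizer $w\ge0$.

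Dilate so that $Q_\e(w)=n$, and translate so that $\E x=0$. For $V=\frac{1-\e}2|H|^2$ we have $\W_V\ge\mathcal G_\e$, with equality at $w$. Hence $w$ minimizes $\W_V$, with a negative value $\mu=\delta_{1/2}(w^2)-\beta/2$. This gives \eqref{min1}, and it shows that $w$, extended by zero, is Lipschitz.

Finally, let $\E\phi^2=1$. Testing \eqref{EL} with $w\phi^2$ gives
\[
0\le\W_V(w\phi)-\mu=2\,\E|\n\phi|^2-\E[\phi^2\log\phi^2],
\]
which is \eqref{min2}.
\end{proof}

We recall two standard consequences of \eqref{min2}; see \cite[Chapter 5]{BGL}. They are the Poincar\'e inequality $\Var\phi\le\E|\n\phi|^2$, and Herbst's estimate $\E e^{t(\phi-\E\phi)}\le e^{t^2/2}$ for $t\in\R$ and $|\n\phi|\le1$. We can now prove the Observation.

\begin{proposition}\label{prop:tail}
The function $f$ of Lemma \ref{lem:min} satisfies $\big\|(|H|-\sqrt n)_+\big\|\le15\sqrt\beta$.
\end{proposition}

\begin{proof}
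{\bf Step 1.} $\Sigma$ is almost a self-shrinker and is close to a plane.

The Poincar\'e inequality gives $\E|x|^2\le n$. So $Y:=v+x$ satisfies
\begin{equation}\label{Y}
\|Y\|^2=(n+\beta)-2n+\E|x|^2\le\beta .
\end{equation}
Let $1\ge p_1\ge\dots\ge p_{n+m}\ge0$ be the eigenvalues of $\E P$; their sum is $n$. Let $\Pi$ be the orthogonal projection onto the span of the first $n$ eigenvectors, and put
\[
z=\Pi^\perp x,\qquad\theta=|\n z|=|P\Pi^\perp|=|P^\perp\Pi| .
\]
The last equality holds because $P$ and $\Pi$ have the same rank. We have $\|\theta\|^2=\sum_{i>n}p_i=\sum_{i\le n}(1-p_i)$, and thus
\[
\Var P=\sum_ip_i(1-p_i)\ge p_n\|\theta\|^2+(1-p_{n+1})\|\theta\|^2\ge\|\theta\|^2 .
\]
The Poincar\'e inequality, Proposition \ref{prop:tilt} and \eqref{min1} now give
\begin{equation}\label{z}
\|z\|^2\le\|\theta\|^2\le\frac\beta{1-\log2}\le4\beta .
\end{equation}

\noindent{\bf Step 2.} A Hardy inequality outside the ball of radius $\sqrt n$.

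Let $\rho=(|x|-\sqrt n)_+$. Since $\E|x|\le\sqrt n$, we have $\rho\le\big||x|-\E|x|\big|$. Writing $e^{t^2/4}=\E_ge^{tg/\sqrt2}$ and using Herbst's estimate, we get
\[
\E e^{\rho^2/4}\le\E_ge^{g^2/4}=\sqrt2 .
\]
We apply the entropy inequality $\E[\phi^2F]\le\Ent(\phi^2)+\E\phi^2\log\E e^F$ with $F=\rho^2/4$. Together with \eqref{min2}, it yields
\begin{equation}\label{hardy}
\|\rho\phi\|^2\le8\|\n\phi\|^2+2\|\phi\|^2 .
\end{equation}
Summing over components, this holds for vector-valued $\phi$ as well.

\medskip
\noindent{\bf Step 3.} A weighted estimate for the tilt.

Put $X=\|\rho\theta\|$. By \eqref{z} and \eqref{hardy}, $\|\rho z\|^2\le40\beta$. Also $\|\n(\rho z)\|\le X+2\sqrt\beta$, so a second application of \eqref{hardy} gives
\[
\|\rho^2z\|\le\big(8(X+2\sqrt\beta)^2+80\beta\big)^{1/2}\le3X+15\sqrt\beta .
\]
Now take $\xi=\rho^2z$ in \eqref{div}. We have $\dv_\Sigma z=\theta^2$, $\la v,z\ra=\la Y,z\ra-|z|^2$ and $|\la\n\rho,z\ra|\le|Pz|\le\theta|z|$. Using \eqref{Y} and \eqref{z}, we obtain
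\begin{align*}
X^2&=\E\big[\rho^2|z|^2-2\rho\la\n\rho,z\ra-\rho^2\la Y,z\ra\big]\\
&\le40\beta+4X\sqrt\beta+\sqrt\beta\,(3X+15\sqrt\beta)=55\beta+7X\sqrt\beta .
\end{align*}
Hence $X\le12\sqrt\beta$.

\medskip
\noindent{\bf Step 4.} Conclusion.

We have $H=P^\perp v=P^\perp(Y-z-\Pi x)$ and $|P^\perp\Pi x|\le\min\{1,\theta\}|x|\le\sqrt n+\rho\theta$. Therefore
\[
(|H|-\sqrt n)_+\le|Y|+|z|+\rho\theta .
\]
The right-hand side has norm at most $(1+2+12)\sqrt\beta$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm2}.} Suppose that \eqref{main} fails, and apply Lemma \ref{lem:min} with $\e=\e_n$. We have $\min\{t,1\}\log2\le\log(1+t)$ for $t\ge0$. So \eqref{remtau} with $\tau=\frac12$, and \eqref{min1}, give
\[
\E\min\{|H|^2,n+1\}\le\frac{n+1}{\log2}\,\E\log\Big(1+\frac{|H|^2}{n+1}\Big)\le\frac{n+1}{\log2}\,\beta .
\]
Since $|H|=\min\{|H|,\sqrt n\}+(|H|-\sqrt n)_+$, Proposition \ref{prop:tail} yields
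\[
\|H\|\le\big(\sqrt{n+1}+15\sqrt{\log2}\big)\sqrt{\frac\beta{\log2}}<(\sqrt n+13)\sqrt{\frac\beta{\log2}}=\sqrt{\frac\beta{\e_n}} .
\]
Here we used $\beta>0$, $\sqrt{n+1}<\sqrt n+\frac12$ and $15\sqrt{\log2}<12.5$. This contradicts $\beta=\e_n\|H\|^2$, and \eqref{main} is proved.

Conversely, suppose that \eqref{main} holds with some $\e\in(0,1)$ in place of $\e_n$. For the constant density on the round sphere of radius $\sqrt{2n(1-\e)}$, it reads
\[
\log\Lambda_n+\frac n2\log(1-\e)\ge0 .
\]
Hence $\e_n^*\le1-\Lambda_n^{-2/n}=n^{-1}\log2+O(n^{-2})$. \qed

\section{LSI and the entropy of self-shrinkers}\label{sec4}

A properly immersed self-shrinker has Euclidean volume growth \cite{DingXin}, and it satisfies $|H|\le|x|/2$. So $\gamma$ is a finite measure, and integrations by parts against Gaussian weights are justified.

\medskip
\noindent{\it Proof of Theorem \ref{thm1}.} Let $\varphi$ have compact support, and define $f$ by $f\,dvol=\varphi\,d\gamma$. As in \cite{Brendle22,WXZ}, formula \eqref{div} with $\xi=x$ gives
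\begin{equation}\label{gauss}
\delta(f)=\int_\Sigma\Big\{\frac{|\n\varphi|^2}\varphi-\varphi\log\varphi+\Big|H+\frac12x^\perp\Big|^2\varphi\Big\}d\gamma .
\end{equation}
On a self-shrinker the last term vanishes and $|H|^2=\frac14|x^\perp|^2$. Thus \eqref{sh1} and \eqref{sh2} follow from \eqref{main} and \eqref{rem}. For general $\varphi$ we use cut-off functions and Fatou's lemma, noting that the integrands on the right-hand sides are bounded below. \qed

\medskip
We turn to Theorem \ref{thm4}. Let $M_t$ be either the mean curvature flow $\sqrt{-t}\,\Sigma$, $t<0$, or the static flow given by the cone over $L$. Let $d$ be its dimension, and let $\lambda$ be $\lambda(\Sigma)$ or $|L|/|\Sp^n|$, respectively. Fix a regular point $x_0\in M_{t_0}$, and put
\[
\Phi_\tau=(4\pi\tau)^{-d/2}e^{-|x-x_0|^2/4\tau},\qquad\Theta(\tau)=\int_{M_{t_0-\tau}}\Phi_\tau .
\]
Huisken's monotonicity formula \cite{Huisken}, in its weighted form \cite[Chapter 4]{EckerBook}, states that
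\begin{equation}\label{huisken}
\frac d{d\tau}\int_{M_{t_0-\tau}}\phi\,\Phi_\tau=\int_{M_{t_0-\tau}}\Big\{(\Delta-\partial_t)\phi+\Big|H+\frac{(x-x_0)^\perp}{2\tau}\Big|^2\phi\Big\}\Phi_\tau .
\end{equation}
In particular $\Theta$ is non-decreasing, and $\Theta(0+)\ge1$. By self-similarity, $\Theta(\tau)\to\lambda$ as $\tau\to\infty$. In the conical case $d\ge7$, so the vertex has zero capacity and is removed by a cut-off, both in \eqref{huisken} and in \eqref{remtau}.

\begin{lemma}\label{lem:flow}
Let $\phi$ be a function on the flow with $0\le\phi\le\min\{|\II|^2,1.01\}$, and let $h(\tau)=\int_{M_{t_0-\tau}}\phi\,\Phi_\tau$. Then
\[
0.6\,\lambda\log\lambda\ge0.32\int_0^{0.6}\tau h(\tau)\,d\tau .
\]
\end{lemma}

\begin{proof}
Take $f=\Phi_\tau/\Theta(\tau)$ on $M_{t_0-\tau}$. The computation \eqref{gauss} at scale $\tau$, and \eqref{huisken} with $\phi=1$, give
\[
\delta_\tau(f)=\log\Theta+\tau\frac{\Theta'}\Theta=(\tau\log\Theta)' .
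\]
By concavity, $\frac12\log(1+\frac\pi4s)\ge0.32\,s$ for $0\le s\le0.61$. So \eqref{remtau} and $\Theta\le\lambda$ imply
\[
(\tau\log\Theta)'\ge0.32\,\tau h(\tau)/\lambda\qquad\text{for }\tau\le0.6 .
\]
Integrating over $(0,0.6)$ proves the lemma.
\end{proof}

We will use the numerical value
\begin{equation}\label{num}
\frac{0.32}{0.6}\int_0^{0.6}\tau e^{-3\tau}d\tau=\frac{0.32}{0.6}\cdot\frac{1-2.8\,e^{-1.8}}9>0.0318 .
\end{equation}

\noindent{\it Proof of Theorem \ref{thm4}.} (i) If $\II\equiv0$, then $\Sigma$ is a union of planes through the origin and $\lambda$ is their number. So assume $\II\not\equiv0$.

We select a point as in \cite{White}. For each $k\ge100$ there is a point of the flow, with position $x_0$, time $t_0\le-1$ and curvature $Q=|\II|>0$, such that
\[
|\II|^2\le(1+1/k)Q^2\quad\text{on }\{|x-x_0|\le k/Q,\ t_0-Q^{-2}\le t\le t_0\}.
\]
Otherwise, starting from any non-flat point at time $-1$, we would find a sequence of points along which $|\II|$ grows geometrically. This sequence would stay in a compact subset of $\R^{n+m}\times(-\infty,-1]$, contradicting properness. After a parabolic rescaling we may assume $Q=1$.

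In any codimension, the evolution equation of $|\II|^2$ (see \cite{AB}) and the matrix inequality of \cite{LiLi} give
\[
(\partial_t-\Delta)|\II|^2\le-2|\n\II|^2+3|\II|^4 .
\]
Fix $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi(0)=1$, and put $\phi=\chi((x-x_0)/k)^2|\II|^2$. Absorbing the cross term into $-2|\n\II|^2$, we get
\[
(\partial_t-\Delta)\phi\le3(1+1/k)\phi+Ck^{-2}\qquad\text{for }t_0-1\le t\le t_0,
\]
with $C$ independent of $k$. Since $h(0+)\ge1$, formula \eqref{huisken} yields $h(\tau)\ge e^{-3\tau}-o(1)$ as $k\to\infty$, uniformly for $\tau\le0.6$. Lemma \ref{lem:flow} and \eqref{num} give $\lambda\log\lambda\ge0.0318$. As $1.03\log1.03<0.0305$, we conclude that $\lambda>1.03$.

(ii) Let $S$ be the squared norm of the second fundamental form of $L$ in the sphere, and let $\kappa=\max S>0$. Simons' identity and \cite{LiLi} give $\Delta_LS\ge2nS-3S^2$. On the cone we have $|\II|^2=S/r^2$, where $r=|x|$. Put
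\[
\varrho=\frac r{\sqrt\kappa},\qquad\eta=(\varrho^{-2}-\varrho^{-3})_+,\qquad\phi=\frac S\kappa\,\eta .
\]
Then $\phi\le|\II|^2$, and $\phi$ attains its maximum $\frac4{27}$ at a point $x_0$ with $\varrho=\frac32$. On $\{\varrho>1\}$, since $n\ge6$,
\[
\Delta\phi=\frac1{\kappa r^2}\Big\{\eta\big(\Delta_LS+(6-2n)S\big)+(n-6)S\varrho^{-3}\Big\}\ge-\frac{3S}{r^2}\,\phi\ge-3\phi .
\]
As $\phi\ge0$ vanishes on $\{\varrho\le1\}$, the inequality $\Delta\phi\ge-3\phi$ holds weakly on the whole cone. By \eqref{huisken}, $h(\tau)\ge\frac4{27}e^{-3\tau}$. Lemma \ref{lem:flow} and \eqref{num} give $\lambda\log\lambda>0.0047$, whence $\lambda>1.004$. \qed

\begin{remark}
Let $d\tilde\gamma=\lambda(\Sigma)^{-1}d\gamma$. In \cite{WXZ} the invariant $\mu_\Sigma$ is defined as the infimum of $\int(|\n\psi|^2/\psi-\psi\log\psi)\,d\tilde\gamma$ over probability densities $\psi$. It is shown there that $\mu_\Sigma\ge-\log\lambda(\Sigma)$, and the relation between the two sides is raised as a problem. Inequality \eqref{sh2} gives
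\[
\mu_\Sigma\ge-\log\lambda(\Sigma)+\frac12\log\Big(1+\frac\pi4\inf_\Sigma|\II|^2\Big).
\]
So the two sides can agree only if $\inf_\Sigma|\II|=0$.
\end{remark}

\end{document}
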